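\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\QX}{\hat{\mathcal{Q}}}
\newcommand{\Prop}{\mathcal{K}}
\newcommand{\PT}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\UP}{\mathrm{UP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\Ppoly}{\mathrm{P/poly}}
\newcommand{\mset}[1]{\{\!\!\{#1\}\!\!\}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dir}{dir}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Canonization and Inversion for the Weisfeiler-Lehman\\ and Sherali-Adams Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$-dimensional Weisfeiler-Lehman algorithm computes an invariant of a graph in polynomial time.
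In the 1990s, Otto asked whether this invariant can be inverted in polynomial time, whether a canonical graph can be chosen from each equivalence class in polynomial time, and whether fixed-point logic with counting defines every polynomial-time property that depends only on the invariant.
He gave positive answers for $k=1$.
We settle the three questions for every $k\ge2$, under complexity assumptions of a kind that cannot be avoided.
Inversion is possible if and only if $\PT=\NP$.
Canonization has polynomial-size circuits if and only if $\NP\subseteq\Ppoly$, and the same holds for every level of the Sherali-Adams hierarchy for graph isomorphism after the first.
The third question has a positive answer if and only if every two disjoint $\NP$ sets can be separated in polynomial time.
The proofs store a satisfying assignment in a graph, so that the invariant is computable without the assignment and yet every graph with that invariant yields one.
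\end{abstract}

\section{Introduction}

The standard relaxations of graph isomorphism come in hierarchies.
The best known are the Weisfeiler-Lehman algorithms (W-L algorithms), the finite variable logics with counting, and the Sherali-Adams relaxations of the isomorphism polytope.
The first two have the same strength \cite{CFI}.
Malkin \cite{Malkin} and, independently, Atserias and Maneva \cite{AM} showed that the third is interleaved with them; see also Grohe and Otto \cite{GO}.
Each level defines an equivalence relation on graphs, and each equivalence class is described by a table of numbers that can be computed in polynomial time from any of its members.

Much less is known about the way back from the table to a graph.
Can one construct a member of a class from its table?
If one member is already at hand, can one at least replace it by a standard member?
Otto \cite{OttoBook,OttoTwo} studied these two problems, called inversion and canonization, as a route to logics for large fragments of polynomial time.
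He solved them at the first level and left the higher levels open.

We show that both problems are hard at all higher levels, and we determine exactly when the intended logical conclusion holds.
It is shown in \cite{Malkin} that a stable partition of tuples and a feasible point of a Sherali-Adams relaxation carry the same information.
Such a point consists of local distributions, and no global object needs to lie behind them.
We construct local distributions that can be written down from a Boolean formula alone and that determine the table, whereas any graph realizing the table solves the formula.

\subsection{Background}

Graphs are finite, simple and uncolored, and are given by adjacency matrices.
Let $G$ have vertex set $V$ of size $n$, and let $k\ge2$.
For $u\in V^k$ and $w\in V$, let $u[i/w]$ be the tuple $u$ with its $i$th entry replaced by $w$.
In round $0$ of the \emph{$k$-dim W-L algorithm}, the value of $u$ is its pattern of equalities and adjacencies.
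In round $t+1$, its value is
\begin{equation}\label{eq:wl}
\Big(\chi_t(u),\ \mset{(\chi_t(u[1/w]),\dots,\chi_t(u[k/w])):w\in V}\Big).
\end{equation}
Here double braces denote a multiset, and $\chi_t(u)$ is the rank of the value of $u$ in the lexicographic order of the values that occur in round $t$.
The partition into classes of equal rank stabilizes before round $n^k$.
The \emph{invariant} $I_k(G)$ lists, for each round $0,\dots,n^k$, the values that occur and their multiplicities.
We write $G\equiv_kH$ if $I_k(G)=I_k(H)$, that is, if the algorithm does not distinguish $G$ from $H$.

The relation $\equiv_k$ is equivalence in the counting logic $C^{k+1}$ with $k+1$ variables \cite{CFI}.
Otto's invariant for $C^{k+1}$ records only the stable partition and its counts.
Since the refinement can be rerun on that record, his invariant and $I_k$ are computable from each other in polynomial time.
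For $k=2$, the record is the table of intersection numbers of the coherent closure of $G$, with the edge classes indicated.

We use two families of polytopes from \cite{Malkin}; both are taken to be empty if $G$ and $H$ have different orders.
The polytope $\T^k_{G,H}$ is the $k$th Sherali-Adams relaxation of Tinhofer's polytope of doubly stochastic matrices $X$ with $XA_G=A_HX$.
The polytope $\QX^k_{G,H}$ has a variable $Y_J\ge0$ for each $J\subseteq V(G)\times V(H)$ with $|J|\le k$.
Its constraints are $Y_\emptyset=1$, $Y_J=0$ whenever $J$ is not a partial isomorphism, and
\begin{equation}\label{eq:sa}
\sum_{w'\in V(H)}Y_{J\cup\{(v,w')\}}=Y_J=\sum_{v'\in V(G)}Y_{J\cup\{(v',w)\}}
\qquad(|J|<k,\ v\in V(G),\ w\in V(H)).
\end{equation}
The \emph{$k$-dim vertex classification algorithm} starts from the same partition as the W-L algorithm.
It classifies a tuple $u$ by the number of neighbors $w$ of $u_i$, and the number of other vertices $w$, for which $u[i/w]$ lies in each current class.

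\begin{theorem}[Malkin \cite{Malkin}]\label{thm:malkin}
Let $k\ge2$.
Then $\QX^{k+1}_{G,H}\ne\emptyset$ if and only if $G\equiv_kH$, and in this case $\T^k_{G,H}\ne\emptyset$.
Moreover, $\T^k_{G,H}\ne\emptyset$ if and only if the $k$-dim vertex classification algorithm does not distinguish $G$ from $H$.
\end{theorem}

An \emph{inverse} of $I_k$ is a function $g$ with $I_k(g(I_k(G)))=I_k(G)$ for all $G$.
A \emph{canonization} of an equivalence relation $\sim$ on graphs is a function $f$ such that $f(G)\sim G$, and such that $f(G)$ and $f(H)$ are isomorphic whenever $G\sim H$.
One usually demands $f(G)=f(H)$.
Our lower bounds hold under the weaker demand and our upper bound meets the stronger one.

These notions are tied to fixed-point logic with counting (FPC).
The following theorem is all that we need to know about this logic.

\begin{theorem}[Otto \cite{OttoFPC,OttoBook}]\label{thm:otto}
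A class of graphs is definable in FPC if and only if, for some $k\ge2$, a polynomial-time algorithm decides from $I_k(G)$ whether $G$ belongs to the class.
\end{theorem}

Call a class of graphs \emph{$k$-invariant} if it is a union of $\equiv_k$-classes.
Every FPC-definable class is in $\PT$ and is $k$-invariant for some $k$.
Otto \cite{OttoBook} asked whether the converse holds, that is, whether $\mathrm{FPC}=\PT\cap C^\omega_{\infty\omega}$.
Polynomial-time inverses of all the $I_k$ would imply that it does.
A polynomial-time canonization of $\equiv_k$, with equal outputs on equivalent inputs, would at least give an effective enumeration of the $k$-invariant classes in $\PT$, and so a logic for them.

For the logic $C^2$, which corresponds to $\T^1_{G,H}$, Otto \cite{OttoTwo} gave polynomial-time inversion and canonization algorithms; see also Kiefer, Schweitzer and Selman \cite{KSS}.
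The closest negative results concern the logics $L^k$ \emph{without} counting, whose invariants were studied by Dawar, Lindell and Weinstein \cite{DLW}.
For $k\ge3$, Grohe proved that $L^k$-equivalence has no polynomial-time canonization unless $\NP\subseteq\Ppoly$ \cite{GroheCanon}, and that the size of the smallest structure with a given $L^k$-invariant has no recursive bound \cite{GroheLarge}.
Counting changes the problem, since the invariant then fixes the size of the structure and of each of its definable relations.
To our knowledge, the questions for three or more variables with counting have remained open; see \cite{GroheSurvey} for a survey.
Recent EXPTIME-completeness results for the W-L algorithm \cite{OAI1,OAI2} take the dimension as part of the input, whereas here it is fixed.

Finally, a \emph{disjoint $\NP$ pair} is a pair $(A,B)$ of disjoint languages in $\NP$.
It is \emph{separable} if some language in $\PT$ contains $A$ and avoids $B$.
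An inseparable pair exists if $\PT\ne\NP\cap\coNP$, and so in particular if integers cannot be factored in polynomial time.
One also exists if $\PT\ne\UP$ \cite{GS}.
A disjoint $\NP$ pair $(A^*,B^*)$ is \emph{complete} if, for every disjoint $\NP$ pair $(A,B)$, some polynomial-time function maps $A$ into $A^*$ and $B$ into $B^*$.
Razborov \cite{Razborov} asked whether a complete pair exists, and it is conjectured that none does \cite{Pudlak}.

\subsection{Our Contribution}

Our first result concerns inversion.

\begin{theorem}\label{thm:inversion}
For every fixed $k\ge2$, it is $\NP$-complete to decide whether a given string is the invariant $I_k(G)$ of some graph $G$.
The invariant $I_k$ has a polynomial-time inverse if and only if $\PT=\NP$.
\end{theorem}

For canonization we treat many relations at once.
Call an equivalence relation $\sim$ on graphs \emph{intermediate} if there is a $k\ge2$ such that, for all $G$ and $H$,
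\[
G\equiv_kH\quad\Longrightarrow\quad G\sim H\quad\Longrightarrow\quad\T^2_{G,H}\ne\emptyset .
\]
By Theorem \ref{thm:malkin}, the relations $G\equiv_kH$ and $\T^k_{G,H}\ne\emptyset$ are intermediate for every $k\ge2$.

\begin{theorem}\label{thm:canon}
Let $\sim$ be intermediate and decidable in polynomial time.
Then $\sim$ has a canonization computed by polynomial-size circuits if and only if $\NP\subseteq\Ppoly$.
If $\sim$ has a polynomial-time canonization, then both $\NP\subseteq\Ppoly$ and $\NP=\UP$.
\end{theorem}

Thus, unless $\NP\subseteq\Ppoly$, the first level of the Sherali-Adams hierarchy is the only one with a polynomial-time canonization.
Next, Otto's question on FPC turns out to be equivalent to a standard question of complexity theory.

\begin{theorem}\label{thm:fpc}
The following statements are equivalent.
\begin{enumerate}
\item For every $k$, every $k$-invariant class of graphs in $\PT$ is definable in FPC.
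\item Every $2$-invariant class of graphs in $\PT$ is definable in FPC.
\item Every disjoint $\NP$ pair is separable.
\end{enumerate}
\end{theorem}

\begin{corollary}
If $\PT\ne\NP\cap\coNP$ or $\PT\ne\UP$, then some polynomial-time graph property is invariant under the $2$-dim W-L algorithm but is not definable in FPC.
\end{corollary}

One might hope that another logic succeeds where FPC fails.
Such a logic would refute the conjecture on complete pairs.

\begin{theorem}\label{thm:logic}
Let $k\ge2$.
Suppose that there is a recursively enumerable list of polynomial-time machines that decide exactly the $k$-invariant classes of graphs in $\PT$.
Then a complete disjoint $\NP$ pair exists.
\end{theorem}

If $\PT=\NP$, then all of these questions have positive answers, so no negative answer can be unconditional without proving $\PT\ne\NP$.
The four theorems come from one construction.
Throughout, a \emph{formula} is a CNF formula with three distinct variables in each clause.

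\begin{theorem}\label{thm:main}
Fix $k\ge2$.
From a formula $F$ and a satisfying assignment $a$, one can construct in polynomial time a graph $G(F,a)$ with the following properties.
\begin{enumerate}
\item From any graph $H$ with $\T^2_{G(F,a),H}\ne\emptyset$, one can compute in polynomial time a satisfying assignment of $F$ that depends only on the isomorphism type of $H$.
\item $G(F,a)\equiv_kG(F,b)$ for all satisfying assignments $a$ and $b$ of $F$.
\item The invariant $I_k(G(F,a))$ can be computed in polynomial time from $F$ alone.
\end{enumerate}
\end{theorem}

Each bit of $a$ is stored as the parity of a Cai-F\"urer-Immerman graph \cite{CFI}.
The new ingredient is a gadget that enforces a clause on three such parities and does not show which literal is true.
Splitting a product of shared bits into local products and masking these with fresh bits is an idea from cryptography \cite{IK,ISW}, and the three properties above are modeled on extraction, witness indistinguishability and simulation \cite{FS}.
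The difference here is that the graph is deterministic and the W-L algorithm inspects all of it.
The use of canonical forms to select witnesses goes back to Blass and Gurevich \cite{BG}; see also \cite{FG,HNOS}.
The step from there to small circuits is Ko's tournament argument \cite{Ko}.

Section \ref{sec:construction} constructs the graphs and proves the first part of Theorem \ref{thm:main}.
Section \ref{sec:SA} constructs a feasible point of the Sherali-Adams relaxation and proves the other two parts.
Section \ref{sec:complexity} derives Theorems \ref{thm:inversion}, \ref{thm:canon}, \ref{thm:fpc} and \ref{thm:logic}.
One routine lemma is left to the appendix.

\section{Combinatorial Construction}\label{sec:construction}

In this section, we define the graphs and show how to read an assignment from any graph that resembles one of them.
Fix a formula $F$ and an integer $m\ge3$.
Theorem \ref{thm:main} will be proved with $m=5k+6$.
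All arithmetic on bits is in $\F$.
When a clause $q$ is under discussion, $i_1,i_2,i_3$ denote its variables and $c_1,c_2,c_3\in\F$ the values that make its literals true.
Thus $a$ satisfies $q$ if and only if
\begin{equation}\label{eq:clause}
(a_{i_1}+c_1)(a_{i_2}+c_2)(a_{i_3}+c_3)=0 .
\end{equation}

\subsection{Cells}

The elements of $M=\{1,\dots,m\}$ are called \emph{ports}, and the elements of $E=\binom M2$ are called \emph{links}.
We identify a port with the corresponding one-element set.
For $y\in\F^E$ and $u\in M$, we write
\[
y_u=\sum_{e\in E:\,u\in e}y_e .
\]
We also put $\varepsilon_1=1$ and $\varepsilon_u=0$ for every port $u\ne1$.

A \emph{face} is a triple $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ of ports and links in which at most two entries are links.
Let $\dir(\sigma)$ be the set of positions that hold links.
The face is a \emph{point}, a \emph{segment} or a \emph{square} if $|\dir(\sigma)|$ is $0$, $1$ or $2$ respectively.
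We write $\sigma\subseteq\tau$ if $\sigma_p\subseteq\tau_p$ for $p=1,2,3$.
Every segment contains exactly two points.
If a point is contained in a square, then exactly two segments lie between them.

We introduce a bit $\lambda^i_e$ for every variable $i$ and link $e$, and a bit $\nu^q_\tau$ for every clause $q$ and square $\tau$.

\begin{definition}
There are two kinds of \emph{cells}.
Each cell $C$ has a set of bits $D(C)$ and a set of ports $\supp(C)$.
\begin{enumerate}
\item For a variable $i$ and a port or link $\sigma$, the cell $(i,\sigma)$ has support $\sigma$ and
\[
D(i,\sigma)=\{\lambda^i_e:e\in E,\ e\supseteq\sigma\}.
\]
\item For a clause $q$ and a face $\sigma$, the cell $(q,\sigma)$ has support $\sigma_1\cup\sigma_2\cup\sigma_3$ and
\[
D(q,\sigma)=D(i_1,\sigma_1)\cup D(i_2,\sigma_2)\cup D(i_3,\sigma_3)\cup\{\nu^q_\tau:\tau\supseteq\sigma\text{ is a square}\}.
\]
\end{enumerate}
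We speak of port, link, point, segment and square cells according to the kind of $\sigma$.
A cell $C'$ is \emph{below} $C$ if $D(C')\subsetneq D(C)$.
\end{definition}

Supports have at most five elements.
Since $m\ge3$, different cells have different sets of bits.
If $\sigma\subsetneq\tau$ are faces, then $(q,\tau)$ is below $(q,\sigma)$.
Link cells and square cells are called \emph{elementary}.
Each bit $\beta$ has its own elementary cell $C_\beta$, namely $(i,e)$ for $\lambda^i_e$ and $(q,\tau)$ for $\nu^q_\tau$.
By the definition,
\begin{equation}\label{eq:closed}
\beta\in D(C)\quad\Longrightarrow\quad D(C_\beta)\subseteq D(C).
\end{equation}

A \emph{marking} $z$ consists of a function $z_C:\F^{D(C)}\to\F$ for each cell $C$.
All our markings are zero except on port cells and segment cells.
Number the cells $1,2,\dots$ in a fixed way, and let $b_1\cdots b_r$ be a binary encoding of $(F,m)$ in which $m$ is written in unary.

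\begin{definition}\label{def:graph}
The graph of a marking $z$ is built as follows.
\begin{enumerate}
\item Take a vertex $(C,x)$ for each cell $C$ and each $x\in\F^{D(C)}$.
Join $(C,x)$ to $(C',x')$ if $C'$ is below $C$ and $x'$ is the restriction of $x$.
\item If $C$ has number $h$, attach $4h+2z_C(x)+1$ new leaves to $(C,x)$, reading $z_C(x)$ as the integer $0$ or $1$.
\item Add a \emph{header}, consisting of a separate star with $4h+2b_h$ leaves for each $h=1,\dots,r$.
\end{enumerate}
\end{definition}

The number of cells is polynomial in $|F|$ and $m$, and each cell has $O(m^2)$ bits.
For fixed $m$, the graph therefore has size polynomial in $|F|$.

\subsection{The Graph of a Satisfying Assignment}

Let $a$ satisfy $F$.
For each clause $q$, let $j=j(q)$ be the least position with $a_{i_j}=c_j$.
Define the marking $z^a$ on port cells by
\begin{equation}\label{eq:port}
z^a_{(i,u)}=\lambda^i_u+a_i\varepsilon_u .
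\end{equation}
For a clause $q$, put $\ell^p_u=z^a_{(i_p,u)}+c_p\varepsilon_u$, and note that $\ell^j_u=\lambda^{i_j}_u$.
For a segment $\rho$ with $\dir(\rho)=\{p\}$, define
\begin{equation}\label{eq:segment}
z^a_{(q,\rho)}=[p=j]\,\lambda^{i_p}_{\rho_p}\prod_{p'\ne p}\ell^{p'}_{\rho_{p'}}
+\sum_{\text{squares }\tau\supseteq\rho}\nu^q_\tau ,
\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise.
Each right-hand side involves only the bits of the cell in question.
We let $G(F,a)$ be the graph of $z^a$.

The marks \eqref{eq:port} are $m$ shares that add up to $a_i$.
Expanding \eqref{eq:clause} in the shares gives one term for each point.
The next lemma says that the segment marks certify that these terms cancel.

\begin{lemma}\label{lem:check}
For every clause $q$ and point $\sigma$, the following identity holds on $\F^{D(q,\sigma)}$:
\[
\sum_{\text{segments }\rho\supseteq\sigma}z^a_{(q,\rho)}=\prod_{p=1}^3\big(z^a_{(i_p,\sigma_p)}+c_p\varepsilon_{\sigma_p}\big).
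\]
\end{lemma}
\begin{proof}
Each bit $\nu^q_\tau$ with $\tau\supseteq\sigma$ occurs twice on the left and cancels.
The remaining terms come from the segments with a link in position $j$.
They add up to $\lambda^{i_j}_{\sigma_j}\prod_{p\ne j}\ell^p_{\sigma_p}=\prod_p\ell^p_{\sigma_p}$.
\end{proof}

\subsection{Recovering an Assignment}

In an arbitrary graph $H$, the \emph{color} of a vertex is its number of neighbors of degree one.
If the cell $C$ has number $h$, let $H_C$ be the set of vertices of color $4h+1$ or $4h+3$.
Such a vertex $v$ has \emph{mark} $z(v)=0$ or $z(v)=1$ respectively.
Two vertices of $H_C$ \emph{agree on} a cell $C'$ below $C$ if they have a common neighbor in $H_{C'}$.

\begin{definition}\label{def:wf}
A graph $H$ is \emph{well formed for $(F,m)$} if the following conditions hold.
\begin{enumerate}
\item[(W1)] The positive even colors of $H$ are exactly $4h+2b_h$ for $h=1,\dots,r$.
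Also, $|H_C|=2^{|D(C)|}$ for each cell $C$.
\item[(W2)] If $C'$ is below $C$, then each $v\in H_C$ has exactly one neighbor in $H_{C'}$, written $v|C'$.
If moreover $C''$ is below $C'$, then any adjacent $v\in H_C$ and $w\in H_{C''}$ have a common neighbor in $H_{C'}$.
\item[(W3)] If $C$ is a square cell, then for each $v\in H_C$ exactly one other vertex of $H_C$ agrees with $v$ on all link cells below $C$.
If $C$ is not elementary, then no two vertices of $H_C$ agree on all elementary cells below $C$.
\item[(W4)] If $C$ is a port cell, then two vertices of $H_C$ have different marks if and only if they disagree on an odd number of link cells below $C$.
\item[(W5)] For every clause $q$, point $\sigma$ and vertex $v\in H_{(q,\sigma)}$,
\[
\sum_{\text{segments }\rho\supseteq\sigma}z\big(v|(q,\rho)\big)=\prod_{p=1}^3\Big(z\big(v|(i_p,\sigma_p)\big)+c_p\varepsilon_{\sigma_p}\Big).
\]
\end{enumerate}
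\end{definition}

The graph $G(F,a)$ is well formed.
Indeed, (W1)--(W3) follow from Definition \ref{def:graph} and \eqref{eq:closed}, (W4) follows from \eqref{eq:port}, and (W5) is Lemma \ref{lem:check}.
By (W1), a graph is well formed for at most one pair $(F,m)$.

\begin{lemma}\label{lem:extract}
From a graph $H$ that is well formed for $(F,m)$, one can compute a satisfying assignment $a(H)$ of $F$ that depends only on the isomorphism type of $H$.
The running time is polynomial in the size of $H$, uniformly in $m$.
\end{lemma}
\begin{proof}
We read $(F,m)$ from the even colors.
Put $v|C=v$ for $v\in H_C$.
By (W2), we have $(v|C')|C''=v|C''$ whenever $D(C'')\subseteq D(C')\subseteq D(C)$.

For each link cell $C$, label the two vertices of $H_C$ by $0$ and $1$ arbitrarily.
For each square cell $C$, condition (W3) divides $H_C$ into pairs that agree on all link cells below $C$.
Label the two vertices of each pair by $0$ and $1$ arbitrarily.
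For any cell $C$ and any $v\in H_C$, define $x(v)\in\F^{D(C)}$ by letting its coordinate $\beta$ be the label of $v|C_\beta$.
This makes sense by \eqref{eq:closed}, and $x(v|C')$ is the restriction of $x(v)$.

We claim that $x$ is injective on each $H_C$.
This is clear for link cells.
For a square cell, the $\lambda$-coordinates determine the pair, and the single $\nu$-coordinate determines the vertex within it.
For any other cell, $x(v)=x(w)$ therefore implies that $v$ and $w$ agree on all elementary cells below $C$, so $v=w$ by (W3).
By (W1), the map $x:H_C\to\F^{D(C)}$ is then a bijection.
Let $o_C\in H_C$ be the vertex with $x(o_C)=0$.
We have $o_C|C'=o_{C'}$ whenever $C'$ is below $C$.

Define
\[
a(H)_i=\sum_{u\in M}z\big(o_{(i,u)}\big).
\]
Fix a clause $q$, and add the equations (W5) for the vertices $o_{(q,\sigma)}$ over all points $\sigma\in M^3$.
The left-hand side vanishes because each segment contains two points.
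The right-hand side factors, and we obtain
\[
0=\prod_{p=1}^3\sum_{u\in M}\Big(z\big(o_{(i_p,u)}\big)+c_p\varepsilon_u\Big)=\prod_{p=1}^3\big(a(H)_{i_p}+c_p\big).
\]
So $a(H)$ satisfies $q$.

It remains to show that $a(H)$ does not depend on the labels.
The vertices $o_{(i,u)}$ depend only on the labels of link cells.
Exchanging the labels of $(i,\{u,u'\})$ changes only $o_{(i,u)}$ and $o_{(i,u')}$ among these vertices.
By (W4), it changes both of their marks, so the sum is unchanged.
\end{proof}

Well-formedness depends on very little information about $H$.
The \emph{type} of an ordered pair $(v,w)$ of vertices records the colors of $v$ and $w$, whether they are equal, whether they are adjacent, and the multiset of colors of their common neighbors.
The \emph{row} of $v$ is the multiset of the types of the pairs $(v,w)$ with $w\in V(H)$.
The \emph{profile} of $H$ is the multiset of its rows.
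Each of (W1)--(W5) is a condition on the profile, and from the profile one can find $(F,m)$ and test these conditions in polynomial time.

\begin{corollary}\label{cor:wf}
If $G$ is well formed for $(F,m)$ and $\T^2_{G,H}\ne\emptyset$, then $H$ is well formed for $(F,m)$.
\end{corollary}
\begin{proof}
The two graphs have the same profile by Lemma \ref{lem:profile} in the appendix.
\end{proof}

Lemma \ref{lem:extract} and Corollary \ref{cor:wf} prove part (1) of Theorem \ref{thm:main}.

\section{Sherali-Adams Relaxations}\label{sec:SA}

In this section, we show that the assignment leaves no trace in the invariant.
Fix $k\ge2$ and put $m=5k+6$, so that the supports of $k+1$ cells never cover $M$.
We write $G_a$ for $G(F,a)$.

\subsection{Local Isomorphisms}

In the graph of a marking, the \emph{block} of a cell $C$ consists of the vertices $(C,x)$ and their leaves, and it has support $\supp(C)$.
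The header is one more block, with empty support.
The support of a vertex is the support of its block.
We name a leaf by its neighbor and a serial number.
For such a graph $X$ and a set $U\subseteq M$, let $X[U]$ be the subgraph induced by the blocks whose support is contained in $U$.
Let $E_U$ be the set of links that meet $U$, and put
\[
S_U=\{s\in\F^E:s_u=\varepsilon_u\text{ for all }u\in U\}.
\]
The set $S_M$ is empty, because $\sum_us_u=0$ for every $s$.
On proper subsets of $M$, however, the uniform distributions are consistent.

\begin{lemma}\label{lem:extend}
Let $U\subseteq U'\subsetneq M$.
There is a map from $S_U$ onto $S_{U'}$ whose fibers have equal size and which does not change the coordinates in $E_U$.
In particular, $S_{U'}\ne\emptyset$.
\end{lemma}
\begin{proof}
Choose a port $u^*\notin U'$.
For each $u\in U'\setminus U$, reset the coordinate $s_{\{u,u^*\}}$ to the unique value for which $s_u=\varepsilon_u$.
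This link is not in $E_U$ and occurs in no other equation of $S_{U'}$.
The resulting map is onto, and its fibers have size $2^{|U'\setminus U|}$.
For the last statement, take $U=\emptyset$.
\end{proof}

For each $s\in\F^E$, we now define a \emph{reference graph} $R_s$ that depends on $F$ but on no assignment.
For a clause $q$ and a face $\sigma$, put
\begin{equation}\label{eq:xi}
\xi^p=\lambda^{i_p}+c_ps\in\F^E,\qquad \xi_\sigma=\xi^1_{\sigma_1}\xi^2_{\sigma_2}\xi^3_{\sigma_3}.
\end{equation}
Let $R_s$ be the graph of the marking $\bar z^s$ given on port cells and segment cells by
\begin{equation}\label{eq:ref}
\bar z^s_{(i,u)}=\lambda^i_u,\qquad
\bar z^s_{(q,\rho)}=[\dir(\rho)=\{1\}]\,\xi_\rho+\sum_{\text{squares }\tau\supseteq\rho}\nu^q_\tau .
\end{equation}

\begin{lemma}\label{lem:local}
Let $a$ satisfy $F$.
For each $s\in\F^E$, there is a partial map $\pi^a_s$ from $V(G_a)$ to $V(R_s)$ such that the following hold whenever $U\subseteq M$ and $s\in S_U$.
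\begin{enumerate}
\item The map $\pi^a_s$ restricts to an isomorphism from $G_a[U]$ to $R_s[U]$ that takes each block to the corresponding block.
\item Both $R_s[U]$ and this isomorphism depend on $s$ only through its coordinates in $E_U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the change of bits $(\lambda,\nu)\mapsto(\tilde\lambda,\tilde\nu)$ given by
\begin{equation}\label{eq:change}
\tilde\lambda^i=\lambda^i+a_is,\qquad
\tilde\nu^q_\tau=\nu^q_\tau+[\dir(\tau)=\{1,j(q)\}]\,\tilde\xi_\tau .
\end{equation}
Here $\tilde\xi$ is \eqref{eq:xi} evaluated at $\tilde\lambda$, so that
\[
\tilde\xi^p=\lambda^{i_p}+(a_{i_p}+c_p)s .
\]
If $j(q)=1$, then the bracket in \eqref{eq:change} is zero for every square.
The term $\tilde\xi_\tau$ involves only $s$ and the $\lambda$-bits of $D(q,\tau)$.
By \eqref{eq:closed}, the change of bits therefore induces a permutation of $\F^{D(C)}$ for every cell $C$, and these permutations commute with restriction.
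The permutation for $C$ and the function $\bar z^s_C$ involve only those coordinates $s_e$ for which $e$ meets $\supp(C)$.

We check that the permutation carries $z^a_C$ to $\bar z^s_C$ whenever $s\in S_{\supp(C)}$.
For a port cell $(i,u)$, we have $s_u=\varepsilon_u$, so
\[
\tilde\lambda^i_u=\lambda^i_u+a_i\varepsilon_u=z^a_{(i,u)} .
\]

Now let $C=(q,\rho)$ be a segment cell with $\dir(\rho)=\{p\}$, and let $j=j(q)$.
For $p'\ne p$, the squares $\tau\supseteq\rho$ with $\dir(\tau)=\{p,p'\}$ arise by replacing the port $\rho_{p'}$ with each link that contains it.
The sum of $\tilde\xi_\tau$ over these squares is therefore $\tilde\xi_\rho$.
It follows that
\[
\sum_{\text{squares }\tau\supseteq\rho}\tilde\nu^q_\tau
=\big([p=1]+[p=j]\big)\,\tilde\xi_\rho+\sum_{\text{squares }\tau\supseteq\rho}\nu^q_\tau .
\]
This also holds when $j=1$, since the two brackets then cancel.
Substituting into \eqref{eq:ref} gives
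\[
\bar z^s_{(q,\rho)}(\tilde\lambda,\tilde\nu)=[p=j]\,\tilde\xi_\rho+\sum_{\text{squares }\tau\supseteq\rho}\nu^q_\tau .
\]
Since $a_{i_j}=c_j$, we have $\tilde\xi^j=\lambda^{i_j}$.
For $p'\ne p$, the port $u=\rho_{p'}$ lies in $\supp(C)$, so $s_u=\varepsilon_u$ and $\tilde\xi^{p'}_u=\ell^{p'}_u$.
The last display is therefore equal to \eqref{eq:segment}.

Define $\pi^a_s$ on the block of each cell $C$ with $s\in S_{\supp(C)}$ by applying the permutation to the vertices $(C,x)$ and keeping the serial numbers of their leaves.
This is a bijection between blocks because marks are preserved.
On the header, let $\pi^a_s$ be the identity.
Both statements follow.
\end{proof}

\subsection{A Feasible Point}

We now average the local isomorphisms.
The next lemma is part (2) of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:feasible}
If $a$ and $b$ satisfy $F$, then $\QX^{k+1}_{G_a,G_b}\ne\emptyset$, and hence $G_a\equiv_kG_b$.
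\end{lemma}
\begin{proof}
For $s\in S_U$, the map $\theta_s=(\pi^b_s)^{-1}\pi^a_s$ is a block-preserving isomorphism from $G_a[U]$ to $G_b[U]$.
In particular, corresponding blocks have equal size, and the graphs have the same order.
Let $J\subseteq V(G_a)\times V(G_b)$ with $|J|\le k+1$.
Choose $U\subsetneq M$ containing the support of $v$ for every $(v,w)\in J$, and put
\[
Y_J=\frac{|\{s\in S_U:\theta_s(v)=w\text{ for all }(v,w)\in J\}|}{|S_U|}.
\]
By Lemma \ref{lem:extend} and part (2) of Lemma \ref{lem:local}, every choice of $U$ gives the same value as the smallest one.

Clearly $Y_J\ge0$ and $Y_\emptyset=1$, and $Y_J=0$ unless $J$ is a partial isomorphism.
Let $|J|\le k$.
For the first equation of \eqref{eq:sa}, compute all terms with one set $U$ that also contains $\supp(v)$.
The equation holds because each $\theta_s$ sends $v$ to exactly one vertex.
In the second equation, only vertices $v'$ in the block corresponding to that of $w$ contribute.
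Compute these terms and $Y_J$ with one set $U$ that also contains $\supp(w)$.
The equation holds because each $\theta_s$ sends exactly one such $v'$ to $w$.
So $Y\in\QX^{k+1}_{G_a,G_b}$, and Theorem \ref{thm:malkin} gives $G_a\equiv_kG_b$.
\end{proof}

\subsection{Computing the Invariant without the Graph}

The feasible point above passes through the reference graphs, which are known without any assignment.
We can run the refinement on them directly.
The next lemma is part (3) of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:simulate}
There is a polynomial-time computable function $\Sigma_k$ on formulas such that $\Sigma_k(F)=I_k(G(F,a))$ whenever $a$ satisfies $F$.
\end{lemma}
\begin{proof}
Suppose that $a$ satisfies $F$.
We use $a$ in the analysis only.
A \emph{state} is a pair $(s,v)$ with $v\in V(R_s)^k$ and $s\in S_U$, where $U=\supp(v)$ is the union of the supports of the entries of $v$.
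The state \emph{represents} the tuple $(\pi^a_s)^{-1}(v)$ of $G_a$.
Since $m$ is fixed, there are polynomially many states, and they can be listed from $F$.

For each $k$-tuple of blocks, fix one $s\in S_U$, where $U$ is the union of their supports.
Call the states $(s,v)$ with this $s$, and with $v$ in the product of these blocks of $R_s$, \emph{principal}.
By Lemma \ref{lem:local}, every $k$-tuple of $G_a$ is represented by exactly one principal state.
In particular, counting the principal states gives the number of rounds.

We compute, round by round, the value and the rank of the tuple represented by each state.
Once the values in a round are known, the principal states give the list of values with their multiplicities, and sorting this list gives the ranks.
In round $0$, the value for $(s,v)$ is the pattern of equalities and adjacencies of $v$ in $R_s$.

Suppose that the ranks in round $t$ are known.
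Let $(s,v)$ be a state, let $U=\supp(v)$, and let $\hat v$ be the tuple that it represents.
For each block $B$, use Lemma \ref{lem:extend} to choose $s'\in S_{U\cup\supp(B)}$ that agrees with $s$ on $E_U$.
By part (2) of Lemma \ref{lem:local}, the pair $(s',v)$ is also a state that represents $\hat v$.
As $w$ runs through the block $B$ of $R_{s'}$, the vertex $\hat w=(\pi^a_{s'})^{-1}(w)$ runs through the block $B$ of $G_a$.
Moreover, $(s',v[i/w])$ is a state that represents $\hat v[i/\hat w]$.
We therefore know the multiset
\[
\mset{(\chi_t(\hat v[1/\hat w]),\dots,\chi_t(\hat v[k/\hat w])):\hat w\in B}.
\]
The sum of these multisets over all blocks, together with $\chi_t(\hat v)$, is the value \eqref{eq:wl} of $\hat v$ in round $t+1$.

This procedure never uses $a$, and it outputs $I_k(G_a)$ in polynomial time.
On an arbitrary formula we run it with the same time bound, and return the empty string if it fails.
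\end{proof}

\section{Comparison of Graphs and Their Invariants}\label{sec:complexity}

In this section, we compare what can be computed from a graph with what can be computed from its invariant.
We use the Cook-Levin theorem in the following standard form.
For every $\NP$ verifier, there is a polynomial-time map $x\mapsto F_x$ from instances to formulas such that certificates for $x$ can be turned into satisfying assignments of $F_x$, and conversely, in polynomial time.
By padding, we may assume that $x$ can be read from $F_x$ in polynomial time.

\subsection{Inversion}

\begin{proof}[Proof of Theorem \ref{thm:inversion}]
The length of $I_k(G)$ is at least the order of $G$, so the range of $I_k$ is in $\NP$.

For hardness, let $F$ be a formula and compute $I=\Sigma_k(F)$.
By Lemma \ref{lem:profile}, a polynomial-time algorithm finds the profile of a graph from its invariant.
Run this algorithm on $I$ with its time bound, and test whether the result satisfies Definition \ref{def:wf} for $(F,5k+6)$.
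If so, output $I$.
Otherwise, output the empty string, which is not an invariant.

If $a$ satisfies $F$, then the test succeeds and the output is $I_k(G(F,a))$.
Conversely, if the output is $I_k(H)$ for some graph $H$, then the test succeeded on the profile of $H$.
Hence $H$ is well formed, and $F$ is satisfiable by Lemma \ref{lem:extract}.
So the range is $\NP$-complete.

A polynomial-time inverse decides the range: run it with its time bound and compute the invariant of its output.
Conversely, if $\PT=\NP$, then a graph with a given invariant can be found by prefix search.
\end{proof}

\subsection{Canonization}

\begin{proof}[Proof of Theorem \ref{thm:canon}]
The lexicographically first graph equivalent to $G$ has the same order as $G$, and it can be found in polynomial time with an $\NP$ oracle.
If $\NP\subseteq\Ppoly$, then this canonization has polynomial-size circuits.

For the converse, let $f$ be a canonization of $\sim$, and choose $k$ such that $\equiv_k$ refines $\sim$.
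For a satisfying assignment $a$ of $F$, put
\[
\operatorname{sel}(F,a)=a\big(f(G(F,a))\big),
\]
where $a(\cdot)$ is the map of Lemma \ref{lem:extract}.
Since $f(G(F,a))\sim G(F,a)$, part (1) of Theorem \ref{thm:main} shows that $\operatorname{sel}(F,a)$ satisfies $F$.
By part (2), the isomorphism type of $f(G(F,a))$ does not depend on $a$.
Hence $\operatorname{sel}(F,a)$ does not depend on $a$ either.

If $f$ is computable in polynomial time, then so is $\operatorname{sel}$.
Every satisfiable formula has exactly one satisfying assignment $a$ with $\operatorname{sel}(F,a)=a$.
Thus satisfiability is in $\UP$, and $\NP=\UP$.

Now assume only that $f$ has polynomial-size circuits.
Then $\operatorname{sel}$ has them too.
Consider the verifier whose instances are unordered pairs $\{F',F''\}$ of distinct formulas, and whose certificates name one of the two formulas and give a satisfying assignment for it.
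By the Cook-Levin theorem, $\operatorname{sel}$ turns any certificate for a pair into a certificate that depends only on the pair.
Call the formula named by this certificate the \emph{winner}.
Given a satisfying assignment of the loser, we can thus compute a satisfying assignment of the winner.

Fix a length $n$.
Among any $N\ge1$ satisfiable formulas of length $n$, some formula loses to at least $(N-1)/2$ of the others.
Starting with all satisfiable formulas of length $n$, put such a formula on a list, discard it together with the formulas to which it loses, and repeat.
The list has at most $n+1$ entries.
We take the list as advice, with one satisfying assignment for each entry.

On an input $F'$ of length $n$, accept if $F'$ is on the list.
Otherwise, for each entry $F''$, use its stored assignment to compute the selected certificate of $\{F',F''\}$, and accept if this certificate names $F'$.
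An unsatisfiable formula is never accepted.
A satisfiable formula is on the list or wins against some entry, so it is accepted.
Therefore $\NP\subseteq\Ppoly$.
\end{proof}

\subsection{Invariant Polynomial Time}

The last two theorems rest on the following lemma.

\begin{lemma}\label{lem:pair}
For every disjoint $\NP$ pair $(A,B)$, there is a $2$-invariant class of graphs $\Prop\in\PT$ with the following property.
For every $k\ge2$, some polynomial-time function maps $A$ into $\{I_k(G):G\in\Prop\}$ and $B$ into $\{I_k(G):G\notin\Prop\}$.
\end{lemma}
\begin{proof}
Consider the verifier whose certificates for $x$ name one of $A$ and $B$ and give a certificate for membership in that set.
Let $F_x$ be the corresponding formula.
Let $\Prop$ be the class of graphs that are well formed for $(F_x,m)$ for some $x\in A$ and some $m\ge3$.
It is $2$-invariant by Theorem \ref{thm:malkin} and Corollary \ref{cor:wf}.

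To decide whether $H\in\Prop$, read $(F,m)$ from the even colors of $H$.
Reject unless $F=F_x$ for some $x$ and $H$ is well formed for $(F_x,m)$.
Otherwise, Lemma \ref{lem:extract} gives a satisfying assignment of $F_x$, and hence a certificate for $x\in A$ or for $x\in B$.
Since $A$ and $B$ are disjoint, this decides whether $x\in A$.
So $\Prop\in\PT$.

Given $k$, take the function $x\mapsto\Sigma_k(F_x)$.
If $x\in A\cup B$, then $F_x$ is satisfiable, so $\Sigma_k(F_x)=I_k(G)$ for a graph $G$ that is well formed for $(F_x,5k+6)$.
This graph lies in $\Prop$ if and only if $x\in A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fpc}]
Statement (1) contains (2).
Assume (2), and let $(A,B)$ be a disjoint $\NP$ pair.
The class $\Prop$ of Lemma \ref{lem:pair} is then definable in FPC.
By Theorem \ref{thm:otto}, for some $k$ a polynomial-time algorithm decides from $I_k(G)$ whether $G\in\Prop$.
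Composing this algorithm with the function of Lemma \ref{lem:pair} separates $A$ from $B$.

Assume (3), and let $\Prop\in\PT$ be $k$-invariant.
The sets $\{I_k(G):G\in\Prop\}$ and $\{I_k(G):G\notin\Prop\}$ are in $\NP$, and they are disjoint by invariance.
A separating algorithm decides membership in $\Prop$ from $I_k(G)$.
By Theorem \ref{thm:otto}, the class $\Prop$ is definable in FPC.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:logic}]
Let $N_1,N_2,\dots$ be the list of machines.
Let $A^*$ consist of the triples $(h,I,1^t)$ for which the enumeration produces $N_h$ within $t$ steps and there is a graph $G$ on at most $t$ vertices such that $I_k(G)=I$ and $N_h$ accepts $G$ within $t$ steps.
Define $B^*$ in the same way with rejection in place of acceptance.
Both sets are in $\NP$.
They are disjoint because each $N_h$ decides a $k$-invariant class.

Let $(A,B)$ be a disjoint $\NP$ pair, and let $\Prop$ and $g$ be the class and the function given by Lemma \ref{lem:pair}.
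The class $\Prop$ is $2$-invariant and hence $k$-invariant, so some $N_h$ decides it.
For $x\in A\cup B$, any graph with invariant $g(x)$ has order polynomial in $|x|$.
Hence, for a suitable polynomial $p$, the function $x\mapsto(h,g(x),1^{p(|x|)})$ maps $A$ into $A^*$ and $B$ into $B^*$.
So $(A^*,B^*)$ is complete.
\end{proof}

\section{Appendix}

Here we verify that the profile is visible to the algorithms under consideration.

\begin{lemma}\label{lem:profile}
If $\T^2_{G,H}\ne\emptyset$, then $G$ and $H$ have the same profile.
For each fixed $k\ge2$, the profile of $G$ can be computed from $I_k(G)$ in polynomial time.
\end{lemma}
\begin{proof}
Suppose that $\T^2_{G,H}\ne\emptyset$.
By Theorem \ref{thm:malkin}, the stable classes of the $2$-dim vertex classification algorithm on $G$ and on $H$ can be matched so that matched classes have the same size, the same pattern of equality and adjacency, and the same counts.
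Each of the following quantities is determined by the class of $(v,w)$, in the same way in both graphs.
\begin{enumerate}
\item The degrees of $v$ and $w$.
These are sums of the neighbor counts in the first and second position.
\item The colors of $v$ and $w$.
For $v$, count the neighbors $y$ of $v$ for which the class of $(y,w)$ shows that $y$ has degree one.
The case of $w$ is symmetric.
\item The type of $(v,w)$.
For each color, count the neighbors $y$ of $v$ for which the class of $(y,w)$ shows that $y$ has this color and is adjacent to $w$.
\item The row of $v$.
For each type, count all vertices $y$ for which the class of $(v,y)$ shows this type.
\end{enumerate}
The sizes of the classes of pairs $(v,v)$ then give the profile.

For the second statement, $I_k(G)$ gives the size and the pattern of each stable class.
For a tuple $u$ in the class, it also gives the multiset over $y$ of the sequences of classes of $u[1/y],\dots,u[k/y]$.
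The classes of $u[2/y]$ and $u[1/y]$ show whether $y$ is adjacent to $u_1$ and to $u_2$ respectively.
So the four steps above can be carried out for each class, with $(u_1,u_2)$ in place of $(v,w)$.
The classes of constant tuples then give the profile.
\end{proof}

\end{document}
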